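\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\wM}{\widetilde M}
\newcommand{\PW}{\mathcal{P}'_W}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arsinh}{arsinh}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{coro}[theo]{Corollary}

\title{Zeta functions and resonances of noncompact\\ negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

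\begin{document}
\maketitle

\begin{abstract}
We consider complete manifolds with pinched negative curvature and bounded derivatives of the curvature, with no assumption on their ends. We prove that their Poincar\'e series and Ruelle zeta functions extend meromorphically up to the entropy at infinity, or up to the pressure at infinity in the weighted case. This half-plane cannot be enlarged in general. We deduce an asymptotic expansion for smoothed counts of closed geodesics. In the strongly positively recurrent and mixing case, we also construct the Ruelle-Pollicott resonances of Gibbs measures, and show that the entropy is a $C^\infty$ function of the metric.
\footnote{Keywords: Negative curvature, geodesic flow, zeta function, resonances, entropy at infinity, counting.}
\footnote{MSC Classification 37C30, 37D35, 37D40.}
\end{abstract}

\section{Introduction}

For the geodesic flow of a compact negatively curved manifold, the asymptotic number of periodic orbits is the first term of a much finer description. The Ruelle zeta function is meromorphic on $\bbC$, as shown by Giulietti-Liverani-Pollicott \cite{GLP} and Dyatlov-Zworski \cite{DZ} in answer to a question of Smale. Its pole at the topological entropy gives the growth of periodic orbits. Its other zeros and poles, the \emph{resonances}, govern the fluctuations around this growth.

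On noncompact manifolds, the first term was obtained by Schapira and Tapie \cite{ST}. If the flow is mixing and the Bowen-Margulis-Sullivan measure is finite, the number of closed geodesics of length at most $T$ through a large compact set is equivalent to $e^{\delta T}/\delta T$, where $\delta$ is the entropy. The finer description has been missing, because the known constructions of resonances need either a compact trapped set or an explicit model for the ends. In this paper we obtain it without such assumptions, down to a threshold which is the \emph{entropy at infinity}.

\medskip

Throughout, $M=\Gamma\backslash\wM$ is a complete nonelementary Riemannian manifold of dimension $d+1\ge2$. Its sectional curvature lies in $[-b^2,-a^2]$ with $a>0$, and each covariant derivative of its curvature tensor is bounded. The group $\Gamma$ need not be finitely generated, and the injectivity radius need not be bounded below. A \emph{potential} is a smooth map $F:T^1M\to\bbC$ which is bounded, together with each of its derivatives, for the Sasaki metric. The case $F=0$ is already of interest.

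For a compact set $W\subset M$, let $\PW$ be the set of primitive periodic orbits of the geodesic flow $(g^t)$ which meet $T^1W$. Write $\ell(p)$ for the period of $p$. Given $o,o'\in\wM$, the zeta function and the Poincar\'e series are
$$
\zeta_W(s)=\prod_{p\in\PW}\frac1{1-w_p(s)},\quad\mbox{where } w_p(s)=e^{\int_pF-s\ell(p)},\qquad\mbox{and}\qquad
P_F(s)=\sum_{\gamma\in\Gamma}e^{\int_o^{\gamma o'}(F-s)}.
$$
Both converge for $\Re s>\delta_F$, where $\delta_F$ is the critical exponent, or pressure, of $\Re F$. We denote by $\delta_F^\infty\le\delta_F$ the \emph{pressure at infinity} of $\Re F$, introduced in \cite{ST19,GST} and recalled in Section \ref{sec:infinity}. It is the weighted growth rate of the excursions outside large compact sets.

\begin{theo}\label{theo:zeta}
For every $\sigma>\delta_F^\infty$ there is a compact set $W_\sigma\subset M$ such that, for every compact set $W\supset W_\sigma$, the function $\zeta_W$ extends meromorphically to $\{\Re s>\sigma\}$. Its zeros and poles in this half-plane, and their orders, do not depend on $W$. The number of those with $|\Im s|\le T$ grows at most polynomially in $T$.
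\end{theo}

\begin{theo}\label{theo:poincare}
For all $o,o'\in\wM$, the Poincar\'e series $P_F$ extends meromorphically to $\{\Re s>\delta_F^\infty\}$.
\end{theo}

Theorem \ref{theo:zeta} attaches to $(M,F)$ a discrete set of resonances in $\{\Re s>\delta_F^\infty\}$. Let $\nu(\rho)\in\bbZ$ be the order of the pole of $\zeta_W$ at $\rho$ for $W$ large, counted negatively at zeros. These numbers determine the distribution of closed geodesics up to the contribution of infinity.

\begin{coro}\label{coro:count}
Let $\sigma>\delta_F^\infty$ and $W\supset W_\sigma$. Let $\psi\in C_c^\infty(\bbR)$ and $\widehat\psi(s)=\int\psi(t)e^{st}dt$. When $T\to+\infty$,
$$
\sum_{p\in\PW}\sum_{n\ge1}\ell(p)\,e^{n\int_pF}\,\psi\big(n\ell(p)-T\big)=\sum_{\Re\rho>\sigma}\nu(\rho)\,\widehat\psi(\rho)\,e^{\rho T}+O(e^{\sigma T}),
$$
and the series on the right converges absolutely.
\end{coro}

A real potential is \emph{strongly positively recurrent} (SPR) when $\delta_F^\infty<\delta_F$. It then has a Gibbs probability measure $\bar m_F$. We refer to \cite{ST19,GST} for many geometrically infinite examples.

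\begin{theo}\label{theo:SPR}
Assume that the geodesic flow is topologically mixing on its nonwandering set, and that $F$ is SPR. Then $\nu(\delta_F)=1$, and the following holds.
\begin{enumerate}
\item For $\phi,\psi\in C_c^\infty(T^1M)$, the Laplace transform
$\displaystyle\int_0^\infty e^{-st}\int\phi\cdot\psi\circ g^t\,d\bar m_F\,dt$
extends meromorphically to $\{\Re s>\delta_F^\infty-\delta_F\}$.
\item For every real potential $G$, the pressure $\lambda\mapsto\delta_{F+\lambda G}$ is real analytic near $0$.
\item Let $F=0$. Let $(\mathsf g_\lambda)_{|\lambda|<1}$ be a smooth family of metrics, where $\mathsf g_0$ is the given one and each tensor $\nabla^k\partial_\lambda^j\mathsf g_\lambda$ is bounded on $M\times(-1,1)$. Then the topological entropy of $\mathsf g_\lambda$ is a $C^\infty$ function of $\lambda$ near $0$.
\end{enumerate}
\end{theo}

The threshold $\delta_F^\infty$ is the right one, even in the presence of a pressure gap.

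\begin{prop}\label{prop:sharp}
Let $F$ be a real potential whose Poincar\'e series converges at $\delta_F$, and $G$ a compactly supported real potential. For almost every $\lambda\in\bbR$, the series $P_{F+\lambda G}$ has no meromorphic extension to a neighbourhood of $\delta^\infty_{F+\lambda G}$.
\end{prop}

For instance, one may take $F=0$ on a $\bbZ^3$-cover of a closed hyperbolic surface \cite{Rees}. If $G$ has positive integral on some periodic orbit, then $F+\lambda G$ is SPR for all large $\lambda$.

\medskip

When $M$ is compact or convex cocompact, $\delta_F^\infty=-\infty$. Theorem \ref{theo:zeta} is then due to \cite{GLP,DZ} and Dyatlov-Guillarmou \cite{DG}, and the Poincar\'e series of compact manifolds were continued by Dang-Rivi\`ere \cite{DR}. With a noncompact trapped set, the closest results concern hyperbolic cusps. Guillarmou-Mazzeo \cite{GM} continued the Poincar\'e series of geometrically finite hyperbolic manifolds. Guedes Bonthonneau-Weich \cite{BW} continued the resolvent of the flow on finite volume manifolds whose cusps have constant curvature. To our knowledge, no continuation beyond $\delta_F$ was available for general ends. Theorem \ref{theo:zeta} has a symbolic counterpart, due to Buzzi \cite{Buzzi}, for the unweighted semi-local zeta functions of countable Markov shifts. The third item of Theorem \ref{theo:SPR} was proved for compact manifolds by Katok-Knieper-Pollicott-Weiss \cite{KKPW}. On SPR manifolds, $C^1$ regularity was obtained in \cite{ST19}, under weaker assumptions on the family of metrics.

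Our proof uses no Markov partition. We cut the orbits by a smooth stopping rule on a compact section, and describe each piece by the distance between its endpoints. The convexity of this distance gives estimates which are uniform over all excursions, whatever the geometry that they meet. Several ingredients come from the compact theory. The use of differential forms goes back to Ruelle \cite{Ruelle}. The reduction of a flow to a system of hyperbolic maps follows Rugh \cite{Rugh}, see also \cite{Jez}. The splitting of a transfer operator into a trace class part and a triangular part is an idea of Baladi-Tsujii \cite{BT}. Poincar\'e series are written as pairings of currents as in \cite{DR}, and zeta functions are used to study the regularity of entropy in \cite{KKPW}.

The set $W$ cannot be dispensed with, since $M$ may carry infinitely many closed geodesics of bounded length. If $M$ is geometrically finite, $\zeta_W$ is the full Euler product for $W$ large, so this product is meromorphic on $\{\Re s>\delta_F^\infty\}$. We do not prove the existence of a resonance free strip, and so we make no claim on the error term for unsmoothed counts.

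\section{Geodesic flow and pressure at infinity}

\subsection{Negative curvature}

Let $\pi$ be the projection from a unit tangent bundle to its base. We use the same letter for an object on $M$ and its lift to $\wM$. Since potentials are bounded and Lipschitz, \cite[Lemma 3.2]{PPS} gives the \emph{Bowen property}: for every $D>0$ there is $C>0$ such that
\begin{equation}\label{eq:bowen}
\Big|\int_x^yF-\int_{x'}^{y'}F\Big|\le C\qquad\mbox{whenever } d(x,x')\le D \mbox{ and } d(y,y')\le D .
\end{equation}
The bounds on the derivatives of the curvature are used mainly through the next lemma.

\begin{lemm}\label{lemm:derivatives}
Consider two smoothly parametrized discs in $\wM$, at distance at least $t_1>0$. Let $c(t)=c(t;x,y)$, $0\le t\le1$, be the geodesic between their points of parameters $x$ and $y$, and $S(x,y)$ its length. Each derivative in $(x,y)$ of $S$, and of $\dot c(t)/S\in T^1\wM$, is bounded by $C(1+S)^C$. The constant $C$ depends only on $M$, on $t_1$, on the order of the derivative, and on bounds for the covariant derivatives of the two parametrizations.
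\end{lemm}

\begin{proof}
Let $Y$ be an iterated covariant derivative of $c$ of order $N\ge1$ in the parameters $(x,y)$. We bound $Y$, $\nabla_tY$ and $\nabla_t^2Y$ by induction on $N$. Differentiating $\nabla_t\dot c=0$ and commuting derivatives gives
$$
\nabla_t^2Y+R(Y,\dot c)\dot c=E .
$$
Here $E$ is a universal sum of contractions of covariant derivatives of $R$ with $\dot c$, with fields of order less than $N$, and with their first two $t$-derivatives. So $E$ is polynomially bounded in $S=|\dot c|$. As the curvature is nonpositive, $|Y|''\ge-|E|$ in the sense of distributions. Hence $\sup|Y|\le|Y(0)|+|Y(1)|+\sup|E|$, and the boundary values are derivatives of the parametrizations. The equation then bounds $\nabla_t^2Y$, and interpolation bounds $\nabla_tY$. Finally, the covariant derivatives of $\dot c$ in $(x,y)$ are the $\nabla_tY$, up to curvature terms of lower order, and $S\ge t_1$.
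\end{proof}

\subsection{Pressure at infinity}\label{sec:infinity}

Following \cite{PS}, associate to a compact set $\widetilde K\subset\wM$ the set
$$
\Gamma_{\widetilde K}=\{\gamma\in\Gamma:\ \exists\, x,y\in\widetilde K,\ [x,\gamma y]\cap\Gamma\widetilde K\subset\widetilde K\cup\gamma\widetilde K\}.
$$
The pressure at infinity $\delta_F^\infty$ is the infimum over $\widetilde K$ of the critical exponents of the series $\sum_{\gamma\in\Gamma_{\widetilde K}}e^{\int_o^{\gamma o}(\Re F-s)}$. It does not change when a compactly supported potential is added to $F$, see \cite{GST}. We use it in the following form, whose proof is taken from \cite[Proposition 3.2]{ST}.

\begin{lemm}\label{lemm:excursions}
Let $\sigma_0>\delta_F^\infty$. There is a compact set $K_0\subset M$ with the following properties.
\begin{enumerate}
\item For a compact set $\mathcal C\subset\wM$, let $\Gamma(\mathcal C)$ be the set of $\gamma\in\Gamma$ such that some segment from $\mathcal C$ to $\gamma\mathcal C$ projects outside $K_0$. Then $\sum_{\gamma\in\Gamma(\mathcal C)}e^{\int_o^{\gamma o}(\Re F-\sigma_0)}<\infty$.
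\item For every compact set $W$, the sum of $|w_p(\sigma_0)|^n$ over $n\ge1$ and over the orbits $p\in\PW$ which avoid $T^1K_0$ is finite.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $\widetilde K$ such that the series over $\Gamma_{\widetilde K}$ converges at $\sigma_0$. By (\ref{eq:bowen}) we may assume that $o\in\widetilde K$. Let $K_0$ be the closed $1$-neighbourhood of the projection of $\widetilde K$.

Let $\gamma\in\Gamma(\mathcal C)$. Outside two end intervals, whose length $T$ depends only on $\mathcal C$, the segment $[o,\gamma o]$ is within distance $1$ of a segment which projects outside $K_0$. Therefore it avoids $\Gamma\widetilde K$ outside these intervals. Discard the finitely many $\gamma$ with $d(o,\gamma o)\le2T$. Let $\gamma^-\widetilde K$ contain the last point of $\Gamma\widetilde K$ in the first interval, and $\gamma^+\widetilde K$ the first point of $\Gamma\widetilde K$ in the second one. Then $(\gamma^-)^{-1}\gamma^+\in\Gamma_{\widetilde K}$, while $\gamma^-$ and $\gamma^{-1}\gamma^+$ belong to a fixed finite set. The first assertion now follows from (\ref{eq:bowen}).

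For the second one, let $\mathcal C$ project onto $W$. Each pair $(p,n)$ is represented by an element of $\Gamma(\mathcal C)$ whose axis meets $\mathcal C$, and distinct pairs give distinct elements. We conclude again by (\ref{eq:bowen}).
\end{proof}

\subsection{Equidistribution of periodic orbits}

This paragraph is only needed for Theorem \ref{theo:SPR}. Let $F$ be real, and assume that the interior of $W$ meets a closed geodesic. Let $\mathcal L_p$ be the Lebesgue measure along $p$. We use three known results.
\begin{itemize}
\item The series $\log\zeta_W(s)=\sum_{p,n}w_p(s)^n/n$ has abscissa of convergence $\delta_F$. When $F=0$, this is the topological entropy. See \cite[Theorem 1.1]{PPS}.
\item If $F$ is SPR, its Gibbs measure is finite \cite[Theorem 1.4]{GST}. Its normalization $\bar m_F$ is then the unique equilibrium state, and its support is the nonwandering set \cite{PPS}.
\item If moreover the flow is topologically mixing and $\delta_F>0$, then by \cite[Theorem 1.1]{ST}, for every bounded continuous map $\Psi$,
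\begin{equation}\label{eq:ST}
\delta_FTe^{-\delta_FT}\sum_{p\in\PW,\ \ell(p)\le T}e^{\int_pF}\,\frac{\mathcal L_p(\Psi)}{\ell(p)}\longrightarrow\bar m_F(\Psi).
\end{equation}
\end{itemize}

\begin{lemm}\label{lemm:abel}
Under the assumptions of Theorem \ref{theo:SPR}, for every bounded continuous map $\Psi$,
$$
\lim_{s\downarrow\delta_F}\ (s-\delta_F)\sum_{p\in\PW}\sum_{n\ge1}w_p(s)^n\,\mathcal L_p(\Psi)=\bar m_F(\Psi).
$$
\end{lemm}

\begin{proof}
Adding a constant to $F$, we may assume that $\delta_F>0$. For the terms $n=1$, the limit follows from (\ref{eq:ST}) by partial summation. With $\Psi=1$, (\ref{eq:ST}) also gives $w_p(\delta_F)\to0$ when $\ell(p)\to\infty$. Moreover $w_p(\delta_F)<1$ for every $p$, since a periodic measure is not an equilibrium state. So the terms $n\ge2$ are negligible.
\end{proof}

\section{Meromorphic continuation}\label{sec:main}

Fix $\sigma>\sigma_0>\delta_F^\infty$. Let $K\subset M$ be a compact set containing the set $K_0$ of Lemma \ref{lemm:excursions} and the projections of $o$ and $o'$.

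The proof has three steps. We first cut the orbits into pieces, each of which is either short or an excursion outside $K$. Next, we show that the transfer operator of each piece is the sum of a trace class operator and a small triangular one, with bounds that can be summed over all pieces. Last, we compute the resulting Fredholm determinants.

\subsection{A smooth stopping rule}

\begin{lemm}\label{lemm:section}
There is a finite disjoint union $\Sigma\subset T^1M$ of closed discs of codimension one, transverse to the flow and disjoint from the fibres over the projections of $o,o'$, and there is a smooth function $\chi:\Sigma\to[0,1]$, with the following properties. The function $\chi$ is the square of a smooth function which vanishes near $\partial\Sigma$. For every $v\in T^1K$, both arcs $g^{(0,1)}v$ and $g^{(-1,0)}v$ meet the interior of $\{\chi=1\}$.
\end{lemm}

\begin{proof}
Cover $T^1K\cup g^{-1}T^1K$ by finitely many sets $g^{(-\varepsilon,\varepsilon)}D'$. Here $\varepsilon<1/4$, and $D'$ is a closed disc in the interior of a transverse disc $D$ such that the flow embeds $[-\varepsilon,3\varepsilon]\times D$. We treat these sets one after the other.

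Let $Y$ be the union of the two fibres and of the discs already built. It is compact, and each orbit meets it at a discrete set of times. So each $v\in D'$ has a disc neighbourhood $D_v\subset D$, and an open interval of times $t\in(\varepsilon,3\varepsilon)$, for which $g^tD_v\cap Y=\emptyset$. Choose finitely many $D_v$ whose interiors cover $D'$, and pairwise distinct such times $t_v$. Add the discs $g^{t_v}D_v$ to $\Sigma$. Every point of $g^{(-\varepsilon,\varepsilon)}D'$ reaches the interior of one of them at a time in $(0,1)$. By compactness, it is enough to take $\chi=1$ on a large compact subset of the interior of $\Sigma$.
\end{proof}

Let $t_0>0$ be a lower bound for the time between two visits of an orbit to $\Sigma$, and for the time between a visit to $\Sigma$ and a visit to one of the two fibres. One may think that an orbit crossing $\Sigma$ at $z$ is stopped there with probability $\chi(z)$. For an orbit segment $c$, or one period of a closed orbit, let
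$$
\beta(c)=\prod(1-\chi(z))\in[0,1]
$$
be the probability of not being stopped. The product is over the crossings $z$ of $\Sigma$, the endpoints of a segment being excluded.

We now choose coordinates. Let $r_0>0$ be small in terms of $t_0$ and of the curvature bounds. Let $v\in\supp\chi$, with a lift $\tilde v$. The image under the exponential map of the ball of radius $r_0$ in $\tilde v^\perp\simeq\bbR^d$ is a disc $D\subset\wM$, with coordinates $x\in\bbR^d$. The geodesic of a vector of $\Sigma$ close to $\tilde v$ crosses $D$ at a nearby point $x$, with momentum $\xi=(\langle\dot c,\partial_{x_l}\rangle)_{l\le d}$. Then $z=(x,\xi)$ is a chart of $\Sigma$ near $v$. We restrict it to an evenly covered neighbourhood $U$ of $v$, on which $|x|$, $|\xi|$ and the travel time to $D$ are less than $r_0$.

Cover $\supp\chi$ by finitely many such charts $U_i$, with lifts $\widetilde U_i$ and discs $D_i$. Write $\chi=\sum_i\chi_i^2$ with $\chi_i\in C_c^\infty(U_i)$ real.

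A \emph{branch} is a triple $e=(i,j,\gamma)$ such that some orbit goes from $\widetilde U_i$ to $\gamma\widetilde U_j$ in positive time. As $r_0$ is much smaller than $t_0$, an orbit of $T^1\wM$ meets each translate of a lifted chart at most once. So the branch defines a diffeomorphism $\Phi_e$ from an open subset of $U_i$ onto an open subset of $U_j$, with a travel time $t_e\ge t_0$. Its \emph{amplitude} is
\begin{equation}\label{eq:amplitude}
\alpha_e(z)=\chi_i(z)\,\chi_j(\Phi_ez)\,\beta\big(g^{[0,t_e(z)]}z\big)\,\exp\int_0^{t_e(z)}\big(F(g^tz)-s\big)\,dt .
\end{equation}
Crossings of $\Sigma$ can only appear or disappear at $\partial\Sigma$, near which $\chi=0$. Hence $\alpha_e$ is smooth, with compact support in the domain of $\Phi_e$. From now on we only keep the branches with $\alpha_e\not\equiv0$.

If $\alpha_e(z)\ne0$ and $t_e(z)>1$, then $g^{[0,t_e(z)-1]}z$ avoids $T^1K$ by Lemma \ref{lemm:section}. Thus there is a compact set $\mathcal C$ such that $\gamma\in\Gamma(\mathcal C)$ for all but finitely many branches. Put $E_e(s)=\sup_z|\exp\int_0^{t_e(z)}(F-s)|$. Since $\sigma>\sigma_0$, Lemma \ref{lemm:excursions} and (\ref{eq:bowen}) give, for every $N$,
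\begin{equation}\label{eq:summable}
\sum_e\,(1+\sup t_e)^N\,E_e(s)\le C_N\,e^{-t_0\Re s}\qquad\mbox{when }\Re s\ge\sigma .
\end{equation}
This is the only estimate on the operators below in which the pressure at infinity plays a role.

\subsection{Generating functions}

For a branch $e=(i,j,\gamma)$, let $S=S_e(x,y)$ be the distance between the point $x$ of $D_i$ and the point $y$ of $\gamma D_j$. Put $\ell_e=\min S_e$. Then $\ell_e\ge t_0/2$ and $t_e=\ell_e+O(r_0)$. By the first variation formula, the graph of $\Phi_e$ is given by
\begin{equation}\label{eq:generating}
z=(x,-\partial_xS),\qquad z'=\Phi_ez=(y,\partial_yS).
\end{equation}
A geodesic is determined by two of its points, so $(x,y)$ is a system of coordinates on this graph. In particular the matrix $S_{xy}$ of mixed derivatives is invertible there. We set $\epsilon_e=\operatorname{sign}\det(-S_{xy})$, and we also regard $\alpha_e$ as a compactly supported function of $(x,y)$.

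\begin{lemm}\label{lemm:convex}
If $r_0$ is small enough, there are $c_0,C_0>0$ such that, on the graph of every branch,
\begin{equation}\label{eq:convex}
c_0\,\mathrm{Id}\le\Hess S_e\le C_0\,\mathrm{Id}\quad\mbox{on }\bbR^{2d},\qquad|S_{xy}|\le C_0\,e^{-a\ell_e}.
\end{equation}
Moreover, for every $N$ there is $C_N$ such that, in the coordinates $(x,y)$,
\begin{equation}\label{eq:CN}
\|S_e\|_{C^N}\le C_N(1+\ell_e)^{C_N},\qquad\|\alpha_e\|_{C^N}\le C_N(1+\ell_e+|s|)^{C_N}E_e(s).
\end{equation}
\end{lemm}

\begin{proof}
Let $X,Y$ be tangent to the two discs at the endpoints of the segment $c$, now parametrized by arclength. Let $J$ be the normal Jacobi field whose boundary values are the components of $X,Y$ orthogonal to $c$. The coordinate lines of the discs have acceleration $O(r_0)$. So the second variation formula shows that the value of $\Hess S$ on $(X,Y)$ is
$$
\int_0^S\big(|J'|^2-\langle R(J,\dot c)\dot c,J\rangle\big)\,dt+O(r_0)\,(|X|^2+|Y|^2).
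$$
The integral is at least $\int(|J'|^2+a^2|J|^2)\ge a\tanh(at_0/4)\,(|J(0)|^2+|J(S)|^2)$. It is at most $C(|J(0)|^2+|J(S)|^2)$, because Jacobi fields minimize the index form. The segment makes an angle $O(r_0)$ with the normals to the discs, so $|J(0)|\ge|X|/2$ and $|J(S)|\ge|Y|/2$. This gives the bounds on $\Hess S$.

The mixed term is $-\langle J_1'(0),X\rangle$, where $J_1$ is the Jacobi field with $J_1(0)=0$ and $J_1(S)=J(S)$. By Rauch's theorem, $|J_1'(0)|\le a|Y|/\sinh(aS)$. This proves (\ref{eq:convex}).

Lemma \ref{lemm:derivatives} bounds the derivatives of $S_e$, $z$, $z'$, $t_e$ and $\int F$. The flow is uniformly transverse to $\Sigma$. By the implicit function theorem, the derivatives of each intermediate crossing point are therefore also polynomially bounded in $\ell_e$. The factor $\beta$ in (\ref{eq:amplitude}) is a product of $O(\ell_e)$ functions of these points, with values in $[0,1]$. So (\ref{eq:CN}) follows from Leibniz's rule.
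\end{proof}

The same proof shows that, at the points of a chart, the distance to a point of the geodesic lying at distance at least $t_0/2$ has positive definite Hessian along $D_i$. The same holds for the Busemann functions of the two ends of the geodesic.

Call a subspace of $\bbR^{2d}$ \emph{positive} if it is a graph $\delta\xi=V\delta x$ with $V$ symmetric positive definite. The unstable direction is positive, as it is the graph of the Hessian of a Busemann function.

\begin{lemm}\label{lemm:sign}
The differential of $\Phi_e$ maps a positive subspace to a positive subspace. The induced map $\delta x\mapsto\delta y$ has a determinant of sign $\epsilon_e$.
\end{lemm}

\begin{proof}
By (\ref{eq:generating}), $(S_{xx}+V)\,\delta x=-S_{xy}\,\delta y$, which gives the sign. The image is the graph of $S_{yy}-S_{yx}(S_{xx}+V)^{-1}S_{xy}$. This is a Schur complement of a positive definite matrix, so it is positive definite.
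\end{proof}

\subsection{Splitting of the transfer operator}

Regard each $U_i$ as a small open subset of its own copy of the torus $(\bbR/2\pi\bbZ)^{2d}$. Fix $0\le q\le2d$. On $q$-forms over the disjoint union of these tori, define
$$
L_e\,\omega=\epsilon_e\,\alpha_e\,\Phi_e^*\omega .
$$
We use the Fourier basis $e^{\ii k\cdot z}dz^I$, with $k=(k_1,k_2)\in\bbZ^d\times\bbZ^d$. The index $I$ and the label of the torus take finitely many values, and we omit them. In the coordinates $(x,y)$, the matrix entry of $L_e$ from the frequency $k'$ to the frequency $k$ is
\begin{equation}\label{eq:entries}
L_e(k,k')=\int\alpha_e\,\Theta\,e^{\ii\vartheta}\,dx\,dy,\qquad
\vartheta=k_1'\cdot y+k_2'\cdot\partial_yS-k_1\cdot x+k_2\cdot\partial_xS .
\end{equation}
Here $\Theta$ is, up to a constant factor, a minor of the Jacobian matrix of $(x,y)\mapsto(z,z')$. It is thus a fixed polynomial in the second derivatives of $S$. The sign $\epsilon_e$ has been absorbed by the change of variables.

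Put $Q(k)=k_1\cdot k_2$, and define the \emph{height} of a frequency by
$$
h(k)=\big\lfloor c_1^{-1}\arsinh Q(k)\big\rfloor\in\bbZ ,
$$
where $c_1$ is given by the next lemma. It says that convexity forces the operator to raise the height.

\begin{lemm}\label{lemm:gain}
There are $c_1,c_2,R_0>0$, independent of $e$, with the following property. If $R=|(k,k')|\ge R_0$ and $|\nabla\vartheta|\le R^{3/4}$ at some point of $\supp\alpha_e$, then
$$
h(k)-h(k')\ge c_2\min(\ell_e,\log R).
$$
\end{lemm}

\begin{proof}
At that point we have
$$
k_1=S_{xx}k_2+S_{xy}k_2'+O(R^{3/4}),\qquad -k_1'=S_{yx}k_2+S_{yy}k_2'+O(R^{3/4}).
$$
By (\ref{eq:convex}), it follows that $|(k_2,k_2')|\ge cR$ if $R_0$ is large. Take the scalar products with $k_2$ and $k_2'$ and add them. Then $Q(k)-Q(k')$ is the value of $\Hess S$ on $(k_2,k_2')$, up to $O(R^{7/4})$. So $Q(k)-Q(k')\ge c'R^2$. Both $Q(k)$ and $Q(k')$ lie in $[-R^2,R^2]$, where $\arsinh'\ge1/(2R^2)$. With $c_1=c'/2$ we obtain
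\begin{equation}\label{eq:one}
h(k)-h(k')\ge1 .
\end{equation}

Now put $\mu=e^{-a\ell_e}+R^{-1/4}$. Taken separately, the two scalar products give
$$
Q(k)\ge c_0|k_2|^2-C\mu R^2,\qquad -Q(k')\ge c_0|k_2'|^2-C\mu R^2 .
$$
If $\mu$ is small, one of these two numbers is at least $c''R^2$, and the other is at least $-C\mu R^2$. As $\mu R^2\ge1$,
$$
\arsinh Q(k)-\arsinh Q(k')\ge\log(2c''R^2)-\log(1+2C\mu R^2)\ge\log(1/\mu)-C' .
$$
This proves the lemma when $\min(\ell_e,\log R)$ is larger than some constant. Otherwise, (\ref{eq:one}) is enough.
\end{proof}

For $m\ge1$, let $\mathcal H_m$ be the Hilbert space of forms with norm
$$
\|\omega\|^2=\sum_ke^{-2mh(k)}\,|\widehat\omega(k)|^2 .
$$
Since $|h(k)|\le C\log(2+|k|)$, it is a space of distributions, in which smooth forms embed continuously and densely. In its natural orthonormal basis, the entries of $L_e$ are $e^{-m(h(k)-h(k'))}L_e(k,k')$. We write
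$$
L_e=A_e+B_e ,
$$
where $B_e$ keeps the entries with $h(k)-h(k')\ge c_2\ell_e$, and $A_e$ keeps the others. In particular $B_e$ strictly raises the height. We denote the trace norm by $\|\cdot\|_1$.

\begin{prop}\label{prop:split}
If $m$ is large enough, there are $C,N$ such that, on $\mathcal H_m$ and for $\Re s\ge\sigma$,
$$
\sum_e\|B_e(s)\|\le\frac12,\qquad\sum_e\|A_e(s)\|_1\le C(1+|s|)^Ne^{-t_0\Re s}.
$$
The sums $B(s)=\sum_eB_e(s)$ and $A(s)=\sum_eA_e(s)$ are holomorphic on $\{\Re s>\sigma\}$, for the operator norm and the trace norm respectively.
\end{prop}

\begin{proof}
The differentials of $\Phi_e^{\pm1}$ are bounded by $Ce^{C\ell_e}$. So for $\Re s\ge\sigma$, the norm of $L_e$ on $L^2$ is at most $Ce^{C\ell_e}$, with $C$ independent of $m$. Let $\Pi_l$ be the projection on the frequencies of height $l$. By orthogonality, the $L^2$ norm of $\sum_l\Pi_{l+r}L_e\Pi_l$ is at most that of $L_e$. On $\mathcal H_m$ this norm is multiplied by $e^{-mr}$. Summing over the integers $r\ge c_2\ell_e$ gives
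$$
\|B_e\|\le2C\,e^{(C-c_2m)\ell_e}.
$$
We have $\ell_e\ge t_0/2$, and the number of branches with $\ell_e\le T$ grows at most exponentially. So $\sum_e\|B_e\|\le1/2$ for $m$ large. Fix such an $m$, with $c_2m>4d$.

We bound $\|A_e\|_1$ by the sum of the moduli of its entries in the orthonormal basis. Let us write $\lesssim$ for an inequality up to a factor $C(1+\ell_e+|s|)^C E_e(s)$, where $C$ may depend on $m$. By (\ref{eq:CN}), we have $|L_e(k,k')|\lesssim1$ for all $k,k'$. This deals with the finitely many entries with $R<R_0$. Consider an entry of $A_e$ with $R\ge R_0$. There are two cases.

Suppose that $|\nabla\vartheta|>R^{3/4}$ on $\supp\alpha_e$. The derivatives of $\vartheta$ are bounded by $R$ times powers of $1+\ell_e$. So each integration by parts in (\ref{eq:entries}) gains a factor $R/|\nabla\vartheta|^2\le R^{-1/2}$, at the cost of a power of $1+\ell_e+|s|$. The weight $e^{-m(h(k)-h(k'))}$ is bounded by a fixed power of $R$. After enough integrations by parts, the weighted entry is $\lesssim R^{-c_2m}$.

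Otherwise Lemma \ref{lemm:gain} applies. As the entry belongs to $A_e$, we have $h(k)-h(k')<c_2\ell_e$. Therefore $h(k)-h(k')\ge c_2\log R$, and the weighted entry is again $\lesssim R^{-c_2m}$.

Summing over $(k,k')\in\bbZ^{4d}$ gives $\|A_e\|_1\lesssim1$, and (\ref{eq:summable}) gives the required bound. All the entries are entire in $s$, and all the series above converge locally uniformly. Holomorphy follows.
\end{proof}

Put $L=A+B$. Since $1-L=(1-B)\big(1-(1-B)^{-1}A\big)$ and $A(s)\to0$ when $s\to+\infty$, the analytic Fredholm theorem shows that
\begin{equation}\label{eq:resolvent}
(1-L(s))^{-1}\mbox{ is meromorphic on }\{\Re s>\sigma\},\mbox{ with polar parts of finite rank.}
\end{equation}

\subsection{Determinants}

In each degree $q$, define the Fredholm determinant
$$
\Delta_q(s)=\det\big(1-(1-B(s))^{-1}A(s)\big).
$$
It is holomorphic on $\{\Re s>\sigma\}$, where it satisfies
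\begin{equation}\label{eq:growth}
|\Delta_q(s)|\le e^{2\|A(s)\|_1}\le e^{C(1+|s|)^N}.
\end{equation}

For a word $\mathbf e=(e_1,\dots,e_r)$, put $L_{\mathbf e}=L_{e_1}\cdots L_{e_r}$ and $B_{\mathbf e}=B_{e_1}\cdots B_{e_r}$. Then $L_{\mathbf e}=\epsilon_{\mathbf e}\alpha_{\mathbf e}\Phi_{\mathbf e}^*$, where $\Phi_{\mathbf e}=\Phi_{e_r}\circ\dots\circ\Phi_{e_1}$, and where $\epsilon_{\mathbf e}$ and $\alpha_{\mathbf e}$ are the products of the signs and amplitudes along the orbit.

\begin{lemm}\label{lemm:trace}
The operator $L_{\mathbf e}-B_{\mathbf e}$ is of trace class, and
$$
\tr(L_{\mathbf e}-B_{\mathbf e})=\sum_{\Phi_{\mathbf e}z=z}\alpha_{\mathbf e}(z)\,\epsilon_{\mathbf e}(z)\,\frac{\tr\Lambda^qD_z\Phi_{\mathbf e}}{|\det(1-D_z\Phi_{\mathbf e})|}.
$$
The sum over $q$ of these traces, with signs $(-1)^{q+d}$, is $\sum_{\Phi_{\mathbf e}z=z}\alpha_{\mathbf e}(z)$.
\end{lemm}

\begin{proof}
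Each term in the expansion of $L_{\mathbf e}-B_{\mathbf e}$ contains a factor $A_{e_l}$, so this operator is of trace class. Let $J_\tau$ be the Fourier multiplier $e^{-\tau|k|^2}$, and $H_\tau$ the corresponding heat kernel of the torus. When $\tau\to0$, $J_\tau$ tends strongly to the identity. The diagonal entries of $B_{\mathbf e}$ vanish, because it raises the height. So the trace is zero unless the word starts and ends in the same chart, and in that case it is the limit of
$$
\tr(J_\tau L_{\mathbf e})=\sum_ke^{-\tau|k|^2}L_{\mathbf e}(k,k)=\int\epsilon_{\mathbf e}\,\alpha_{\mathbf e}\,\tr(\Lambda^qD_z\Phi_{\mathbf e})\,H_\tau(\Phi_{\mathbf e}z-z)\,dz .
$$
The fixed points of $\Phi_{\mathbf e}$ lie on closed orbits, so they are hyperbolic. The formula follows.

At a fixed point, let $\mathsf P=D_z\Phi_{\mathbf e}$, and let $\mathsf P^u$ be its restriction to the unstable direction. We have $\sum_q(-1)^q\tr\Lambda^q\mathsf P=\det(1-\mathsf P)$, which has the sign of $(-1)^d\det\mathsf P^u$. The unstable direction is positive, so $\det\mathsf P^u$ has sign $\epsilon_{\mathbf e}$ by Lemma \ref{lemm:sign}. This gives the last assertion.
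\end{proof}

Let $\mathsf P_p$ be the linearized Poincar\'e map of a primitive periodic orbit $p$, and $\epsilon_p$ the sign of its unstable determinant.

\begin{prop}\label{prop:det}
For $\Re s$ large,
\begin{equation}\label{eq:det}
\log\Delta_q(s)=-\sum_p\sum_{n\ge1}\frac{1-\beta(p)^n}{n}\,w_p(s)^n\,\frac{\epsilon_p^n\,\tr\Lambda^q\mathsf P_p^n}{|\det(1-\mathsf P_p^n)|},
\end{equation}
and
\begin{equation}\label{eq:product}
\prod_{q=0}^{2d}\Delta_q(s)^{(-1)^{q+d+1}}=\prod_p\frac{1-\beta(p)w_p(s)}{1-w_p(s)} .
\end{equation}
The series (\ref{eq:det}) converges absolutely for $\Re s>\delta_F$, and for $\Re s>\delta_F-a$ when $q\ne d$.
\end{prop}

\begin{proof}
For $s$ real and large, $\sum_e(\|A_e\|_1+\|B_e\|)<1$. For $0\le t\le1$, the logarithmic derivative in $t$ of $\det(1-(1-tB)^{-1}tA)$ is then $-\tr\big((1-tL)^{-1}L-(1-tB)^{-1}B\big)$. Hence
$$
\log\Delta_q=-\sum_{r\ge1}\frac1r\tr(L^r-B^r)=-\sum_{r\ge1}\frac1r\sum_{|\mathbf e|=r}\tr(L_{\mathbf e}-B_{\mathbf e}).
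$$
Apply Lemma \ref{lemm:trace}, and collect the fixed points which go $n$ times around a given primitive orbit $p$. Such a fixed point is described by a set of $r\ge1$ stops among the crossings of $\Sigma$ by the $n$-fold cover of $p$, a chart at each stop, and a choice of first stop. These data are taken modulo the deck group $\bbZ/n\bbZ$, which acts freely on them. The $r$ choices of first stop cancel the factor $1/r$. After summing over the charts, each stop contributes $\sum_i\chi_i^2=\chi$, and each other crossing contributes $1-\chi$. The sum over all nonempty sets of stops is $1-\beta(p)^n$. This gives (\ref{eq:det}), and (\ref{eq:product}) follows from the last assertion of Lemma \ref{lemm:trace}.

Only the orbits crossing $\Sigma$ contribute, and they have length at least $t_0$. The map $\mathsf P_p$ has $d$ eigenvalues of modulus at least $e^{a\ell(p)}$, and $d$ eigenvalues of modulus at most $e^{-a\ell(p)}$. So the last quotient in (\ref{eq:det}) is bounded, and it is $O(e^{-an\ell(p)})$ if $q\neq d$. This proves the convergence. The identities extend from large real $s$ by analyticity.
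\end{proof}

\subsection{Conclusion}

\subsubsection{Proof of Theorem \ref{theo:zeta}}

Let $W\supset K\cup\pi(\Sigma)$ be compact. By (\ref{eq:product}),
\begin{equation}\label{eq:zeta}
\zeta_W(s)=\prod_{q=0}^{2d}\Delta_q(s)^{(-1)^{q+d+1}}\cdot\prod_{p\in\PW}\frac1{1-\beta(p)w_p(s)} .
\end{equation}
If $p$ meets $T^1K$, then $\beta(p)=0$. By Lemma \ref{lemm:excursions}, the last product is therefore the exponential of a bounded holomorphic function on $\{\Re s>\sigma_0\}$. So $\zeta_W$ is meromorphic on $\{\Re s>\sigma\}$, and its zeros and poles there are those of the first product, which does not depend on $W$.

For the quantitative statements, we make the whole construction with a slightly smaller exponent $\sigma_1\in(\delta_F^\infty,\sigma)$, and we take for $W_\sigma$ the resulting set $K\cup\pi(\Sigma)$. Fix $\sigma'\in(\sigma_1,\sigma)$. By (\ref{eq:det}), there is $\sigma_2>\max(\sigma,\delta_F)$ such that $|\Delta_q-1|\le1/2$ on $\{\Re s\ge\sigma_2\}$. Apply Jensen's formula and the Borel-Carath\'eodory lemma on discs centred at $\sigma_2+\ii t$, using (\ref{eq:growth}). We find that $\Delta_q$ has $O((1+|t|)^N)$ zeros $\rho$ in the disc $\mathbb D_t$ with this centre and radius $\sigma_2-(\sigma_1+\sigma')/2$. Moreover, on the segment $[\sigma',\sigma_2]+\ii t$,
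\begin{equation}\label{eq:logder}
\frac{\Delta_q'}{\Delta_q}(s)=\sum_{\rho\in\mathbb D_t}\frac1{s-\rho}+O\big((1+|t|)^N\big).
\end{equation}
The first of these estimates gives the polynomial bound on the number of resonances. \qed

\subsubsection{Proof of Corollary \ref{coro:count}}

By Fourier inversion, the left hand side equals
$$
\frac1{2\pi\ii}\int_{\Re s=\sigma_2}-\frac{\zeta_W'}{\zeta_W}(s)\,\widehat\psi(s)\,e^{sT}\,ds .
$$
The function $\widehat\psi$ decays faster than any power in vertical strips. The number of zeros of the $\Delta_q$ grows polynomially. So we can choose heights $t_l\in(l,l+\frac12)$, $l\in\bbZ$, and abscissae $x_l\in(\sigma',\sigma)$, such that the segments $[\sigma',\sigma_2]+\ii t_l$ and $x_l+\ii[t_l,t_{l+1}]$ stay at distance at least $c(1+|l|)^{-N}$ from these zeros. By (\ref{eq:zeta}) and (\ref{eq:logder}), $\zeta_W'/\zeta_W$ is polynomially bounded on these segments.

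Move the contour to the staircase formed by the vertical segments and the horizontal pieces which join them. The new integral is $O(e^{\sigma T})$. The residues $\nu(\rho)\widehat\psi(\rho)e^{\rho T}$ are absolutely summable, and those with $\Re\rho\le\sigma$ contribute $O(e^{\sigma T})$. \qed

\subsubsection{Proof of Theorem \ref{theo:poincare}}

We work with $q=d$. An \emph{entrance} is a pair $(j,\gamma)$ such that some orbit goes from the fibre over $o$ to $\gamma\widetilde U_j$. Let $S^-(y)$ be the distance from $o$ to the point $y$ of $\gamma D_j$. These orbits arrive at the points $\iota(y)=(y,\partial S^-(y))$. Define their amplitude $\alpha^-(y)$ as in (\ref{eq:amplitude}), without the first factor.

In the same way, an \emph{exit} is a pair $(i,\gamma)$ such that some orbit goes from $\widetilde U_i$ to the fibre over $\gamma o'$. These orbits leave from the points $(x,-\partial S^+(x))$, where $S^+$ is the distance to $\gamma o'$. Their amplitude $\alpha^+(x)$ is defined without the second factor.

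By Lemma \ref{lemm:section}, only finitely many entrances and exits have a nonzero amplitude. The Hessians of $S^\pm$ are positive definite on the supports of the amplitudes. Define a linear form and a current of degree $d$ by
$$
u(\omega)=\sum_{\rm entrances}\int\alpha^-\,\iota^*\omega,\qquad
v=\sum_{\rm exits}\alpha^+(x)\;\delta_0\big(\xi+\partial S^+(x)\big)\bigwedge_{l=1}^d d\big(\xi_l+\partial_lS^+(x)\big),
$$
where $\delta_0$ is the Dirac mass at the origin of $\bbR^d$.

The Fourier coefficients of $v$ are integrals with phase $-k_1\cdot x+k_2\cdot\partial S^+(x)$. They decay rapidly unless $k_1=(\Hess S^+)k_2+O(|k|^{3/4})$ somewhere on the support. In that case $Q(k)\ge c|k|^2$ for $k$ large, so that $h(k)\ge c\log|k|$. Similarly, the values of $u$ on the Fourier basis decay rapidly except where $h(k)\le-c\log|k|$. So for $m$ large, $v\in\mathcal H_m$ and $u\in\mathcal H_m^*$, and both are entire in $s$.

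For a word $\mathbf e$, possibly empty, $u(L_{\mathbf e}v)$ is the limit of $u(L_{\mathbf e}J_\tau v)$ when $\tau\to0$. By Lemma \ref{lemm:sign}, the image of $\Phi_{\mathbf e}\circ\iota$ has positive tangent spaces, say with matrices $V$. It is transverse to the submanifold $\{\xi+\partial S^+(x)=0\}$, since $V+\Hess S^+$ is positive definite. So the limit is a sum over the intersection points. Each of them contributes $\epsilon_{\mathbf e}\,\alpha^-\alpha_{\mathbf e}\alpha^+$, times the sign of the Jacobian of $\xi+\partial S^+(x)$ as a function of $y$. By Lemma \ref{lemm:sign} this sign is $\epsilon_{\mathbf e}$, so the contribution is $\alpha^-\alpha_{\mathbf e}\alpha^+$.

These intersection points correspond to the segments $[o,\gamma o']$, equipped with a nonempty set of stops and a chart at each stop. Summing as in Proposition \ref{prop:det}, we get for $s$ real and large
$$
u\big((1-L(s))^{-1}v\big)=\sum_{\gamma\in\Gamma}\big(1-\beta([o,\gamma o'])\big)\,e^{\int_o^{\gamma o'}(F-s)} .
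$$
Since $o$ projects into $K$, we have $\beta([o,\gamma o'])=0$ as soon as $d(o,\gamma o')>1$. So the right hand side differs from $P_F(s)$ by an entire function. By (\ref{eq:resolvent}), $P_F$ is meromorphic on $\{\Re s>\sigma\}$, and $\sigma>\delta_F^\infty$ was arbitrary. \qed

\section{Strongly positively recurrent potentials}

In this section we prove Theorem \ref{theo:SPR}. We write $\delta=\delta_F$, and we take $\sigma<\delta$ and $W$ large. Lemma \ref{lemm:abel} with $\Psi=1$ says that $-\zeta_W'/\zeta_W(s)\sim1/(s-\delta)$. Hence $\nu(\delta)=1$.

\subsection{Correlations}

Choose $K$ so that $T^1K$ contains the supports of $\phi$ and $\psi$. Fix $s'$ with $\Re s'>0$, and pick a vector $v_p$ on each orbit $p$. For $\Re s>\delta$, let
$$
X(s)=\sum_{p\in\PW}\sum_{n\ge1}w_p(s)^n\int_0^{\ell(p)}\!\!\int_0^{n\ell(p)}\phi(g^uv_p)\,\psi(g^{u+t}v_p)\,e^{-s't}\,dt\,du .
$$
Extending the inner integral to $[0,\infty)$ changes $X$ by a function which is bounded near $s=\delta$. By Lemma \ref{lemm:abel}, $(s-\delta)X(s)$ thus converges, when $s\downarrow\delta$, to the value at $s'$ of the Laplace transform that we want to continue.

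Define operators $L^\phi$, $L^\psi$ and $L^{\phi\psi}$ like $L(s)$, after multiplying the amplitude $\alpha_e(z)$ respectively by
$$
\int_0^{t_e}\phi(g^uz)\,e^{-s'(t_e-u)}du,\qquad\int_0^{t_e}\psi(g^uz)\,e^{-s'u}du,\qquad
\iint_{0<u<u'<t_e}\phi(g^uz)\,\psi(g^{u'}z)\,e^{-s'(u'-u)}du\,du' .
$$
By Lemma \ref{lemm:section}, the new amplitudes vanish where $t_e>2$. So only finitely many branches occur. The proofs of Proposition \ref{prop:split} and Lemma \ref{lemm:trace} apply to them, and the three operators are bounded on $\mathcal H_m$ and entire in $(s,s')$. Put
$$
Y(s,s')=L^{\phi\psi}+L^\phi\,(1-L(s+s'))^{-1}L^\psi .
$$
Let $Y_B$ be the same expression, with each of the four transfer operators replaced by its triangular part.

A term of $X$ is a closed orbit with two marked points. Sum over the sets of stops on this orbit. There are three cases.
\begin{itemize}
\item The arc from the first mark to the second one contains no stop. This gives the term $L^{\phi\psi}$ of $Y$.
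\item This arc and the complementary arc both contain a stop. This gives the second term of $Y$.
\item The complementary arc contains no stop. Then $t\ge n\ell(p)-1$. So the total contribution $X_0(s)$ of this case is holomorphic on $\{\Re s>\delta-\Re s'\}$.
\end{itemize}
By Lemma \ref{lemm:trace}, for $s$ real and large,
$$
X(s)-X_0(s)=\sum_q(-1)^{q+d}\,\tr\Big(Y(s,s')\,(1-L(s))^{-1}-Y_B(s,s')\,(1-B(s))^{-1}\Big).
$$
The operator under the trace is meromorphic on $\{\Re s>\sigma\}$ for the trace norm, so the identity extends to $\Re s>\delta$. Suppose that $\delta+s'$ is not a pole of $(1-L)^{-1}$. Let $\sum_{l\ge1}(s-\delta)^{-l}\,T_l$ be the polar part of $(1-L(s))^{-1}$ at $\delta$. It is a finite sum and the $T_l$ have finite rank. Then
$$
\lim_{s\downarrow\delta}\,(s-\delta)X(s)=\sum_q(-1)^{q+d}\sum_{l\ge1}\frac{\tr\big(\partial_s^{l-1}Y(\delta,s')\,T_l\big)}{(l-1)!},
$$
because the right hand side is the residue of $X$ at $\delta$. By (\ref{eq:resolvent}), this expression is meromorphic in $s'$ on $\{\Re s'>\sigma-\delta\}$. As $\sigma>\delta_F^\infty$ is arbitrary, the first item follows.

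\subsection{Regularity of the pressure}

Now take $\max(\delta_F^\infty,\delta-a/2)<\sigma_0<\sigma<\delta$. By Proposition \ref{prop:det}, $\log\Delta_q$ is holomorphic and bounded on $\{\Re s>\sigma\}$ for $q\ne d$. So (\ref{eq:zeta}) becomes
\begin{equation}\label{eq:inverse}
\frac1{\zeta_W(s)}=\Delta_d(s)\,e^{\kappa(s)},\qquad\mbox{with $\kappa$ holomorphic and bounded on }\{\Re s>\sigma\}.
\end{equation}

Replace $F$ by $F+\lambda G$, with $\lambda\in\bbC$ small. The amplitudes are holomorphic in $\lambda$, and their moduli change by a factor at most $e^{|\lambda|\,\|G\|_\infty t_e}$. This is absorbed by the gap between $\sigma_0$ and $\sigma$. So the function $f(s,\lambda)$ given by (\ref{eq:inverse}) is holomorphic in both variables near $(\delta,0)$. The zero of $f(\cdot,0)$ at $\delta$ is simple, since $\nu(\delta)=1$.

For real $\lambda$, the series $-\log f(\cdot,\lambda)$ has nonnegative coefficients. By Landau's theorem, it is singular at its abscissa of convergence $\delta_{F+\lambda G}$. Hence $f(\delta_{F+\lambda G},\lambda)=0$. As $\delta_{F+\lambda G}=\delta+O(\lambda)$, the implicit function theorem gives the second item.

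\subsection{Regularity of the entropy}

Let $F=0$, with $\sigma_0,\sigma$ as in the previous paragraph and $\sigma_0>0$. The set $\PW$ is defined by $\mathsf g_0$. For $p\in\PW$, let $\ell_\lambda(p)$ be the length of the closed $\mathsf g_\lambda$-geodesic freely homotopic to $p$. Put
$$
f(s,\lambda)=\prod_{p\in\PW}\big(1-e^{-s\ell_\lambda(p)}\big).
$$

\emph{Step 1. For $W$ large and $\lambda$ small, $f(\cdot,\lambda)$ is holomorphic on $\{\Re s>\sigma\}$, and bounded on its compact subsets uniformly in $\lambda$.}

The metrics $\mathsf g_\lambda$ satisfy our standing assumptions uniformly, with curvature bounds close to those of $\mathsf g_0$. Their distances satisfy $e^{-C|\lambda|}d\le d_\lambda\le e^{C|\lambda|}d$. By the Morse lemma, there is $D$ such that their segments and axes are at Hausdorff distance at most $D$ from the corresponding ones for $\mathsf g_0$. Let $K$ contain the $D$-neighbourhood of $K_0$, and let its interior contain the $D$-neighbourhood of some closed geodesic. If a $\mathsf g_\lambda$-segment avoids $K$, the $\mathsf g_0$-segment with the same endpoints avoids $K_0$. So the sums of Lemma \ref{lemm:excursions}, taken for $\mathsf g_\lambda$, the set $K$ and a fixed exponent in $(\sigma_0,\sigma)$, are bounded uniformly in $\lambda$.

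Identify the unit tangent bundles by rescaling. For all $\lambda$, use the section $\Sigma$, the functions $\chi_i$ and the discs $D_i$ chosen for $\mathsf g_0$. The conditions imposed on them persist for $\lambda$ small, so all the constants of Section \ref{sec:main} are uniform. Let $W$ contain the $D$-neighbourhood of $K\cup\pi(\Sigma)$. Then $\PW$ contains every class whose $\mathsf g_\lambda$-geodesic meets $K$ or crosses $\Sigma$, and the $\mathsf g_\lambda$-geodesics of all its classes meet a fixed compact set. Therefore (\ref{eq:zeta}) and (\ref{eq:inverse}) hold for $1/f(\cdot,\lambda)$ in place of $\zeta_W$, with uniform bounds. The claim follows from (\ref{eq:growth}).

\medskip

\emph{Step 2. For each $j$, we have $|\partial_\lambda^j\ell_\lambda(p)|\le C_j(1+\ell(p))^{C_j}$.}

The proof of Lemma \ref{lemm:derivatives} goes through with $\lambda$ as an additional parameter, since differentiating the connection only adds bounded tensors to the source term $E$. Fix $\lambda_1$. Let $\gamma$ represent $p$, with a $\mathsf g_{\lambda_1}$-axis passing through a fixed compact set. Take a small disc orthogonal to this axis at a point of that set. For $\lambda$ near $\lambda_1$, $\ell_\lambda(p)$ is the minimum over this disc of $x\mapsto d_\lambda(x,\gamma x)$. The derivatives of this function in $(\lambda,x)$ are polynomially bounded in $\ell(p)$. The lengths $\ell(p)$ are bounded below, so the proof of (\ref{eq:convex}) bounds its Hessian in $x$ from below at the minimum, uniformly in $p$ and $\lambda_1$. The implicit function theorem gives the claim at $\lambda_1$.

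\medskip

\emph{Step 3. Conclusion.}

Consider three discs centred at $\delta+2$, with radii $1<R_1<R_2$ such that $2<R_1$ and $R_2<\delta+2-\sigma$. On the smallest one, Step 2 shows that $f$ is smooth in $\lambda$, with each derivative bounded. So the $j$-th finite difference of $f$ in $\lambda$, with step $\eta$, is $O(\eta^j)$ there. By Step 1 it is $O(1)$ on the largest disc. By Hadamard's three circles theorem, it is $O(\eta^{j\theta})$ on the middle disc, where $\theta\in(0,1)$ does not depend on $j$.

The case $j=1$ shows that $f$ is continuous in $\lambda$. A continuous function whose $j$-th differences are $O(\eta^{j\theta})$ is of class $C^N$ for all $N<j\theta$, with bounds depending only on the implied constant and on its supremum \cite[Chapter 2]{DL}. As $j$ is arbitrary and $f$ is holomorphic in $s$, the function $f$ is $C^\infty$ near $(\delta,0)$. As in the previous paragraph, the entropy of $\mathsf g_\lambda$ is a zero of $f(\cdot,\lambda)$ which tends to $\delta$ with $\lambda$, and $\partial_sf(\delta,0)\ne0$. The implicit function theorem gives the third item. \qed

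\section{Optimality of the half-plane}

We prove Proposition \ref{prop:sharp}. Write $\delta=\delta_F$. By Landau's theorem, $P_F$ is singular at $\delta$. This singularity is not a pole, since $P_F$ is bounded on $(\delta,+\infty)$. Theorem \ref{theo:poincare} therefore forces $\delta_F^\infty=\delta$. As $G$ has compact support, $\delta_{F+\lambda G}^\infty=\delta$ for all $\lambda\in\bbC$. By Theorem \ref{theo:poincare} again, each $P_{F+\lambda G}$ is meromorphic on $\{\Re s>\delta\}$.

Let $I\subset\bbR\setminus\{0\}$ be a compact interval. Let $\Omega$ be a disc centred at $0$ and containing $I$, with $I$ removed. Choose $s_0$ real and so large that $P_{F+\lambda G}(s)$ converges uniformly for $\Re s\ge s_0-1$ and $\lambda$ in a neighbourhood of $\overline\Omega$. Its Taylor coefficients $a_n(\lambda)$ at $s_0$ are then holomorphic and uniformly bounded there. Let $R(\lambda)$ be the radius of the largest disc centred at $s_0$ on which $P_{F+\lambda G}$ is meromorphic. We know that
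$$
R(\lambda)\ge s_0-\delta=R(0).
$$

Let $R_l(\lambda)$ be the radius of the largest such disc which contains fewer than $l$ poles, counted with multiplicity. These radii increase to $R(\lambda)$. Hadamard's theorem on Hankel determinants \cite{Had} states that
$$
\limsup_{n\to\infty}\frac1n\log\big|\det\big(a_{n+i+j}(\lambda)\big)_{0\le i,j<l}\big|=-\log\big(R_1(\lambda)\cdots R_l(\lambda)\big).
$$
The functions under the limit are subharmonic, and bounded above uniformly in $n$. Let $\mu$ be the harmonic measure of $\Omega$ seen from $0$. Apply the submean inequality and Fatou's lemma, divide by $l$, and let $l\to\infty$ by monotone convergence. We obtain
$$
\log R(0)\ge\int_{\partial\Omega}\log R(\lambda)\,d\mu(\lambda).
$$
So $R(\lambda)=s_0-\delta$ for $\mu$-almost every $\lambda$, and in particular for Lebesgue-almost every $\lambda\in I$. If $P_{F+\lambda G}$ extended meromorphically to a neighbourhood of $\delta$, we would have $R(\lambda)>s_0-\delta$. As $I$ is arbitrary, the proposition follows. \qed

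\begin{rema}\rm
If some compact set $W$ meets all closed geodesics, the same conclusion holds for $\zeta_W$. Indeed, for the potential $F$, the series $\log\zeta_W$ has nonnegative coefficients and converges at its abscissa $\delta$. So $\zeta_W$ is not meromorphic near $\delta$, and the argument above applies with Theorem \ref{theo:zeta} in place of Theorem \ref{theo:poincare}.
\end{rema}

\end{document}
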